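\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\BR}{{\mathbb R}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\BQ}{{\mathbb Q}}
\newcommand{\Kv}{{\mathcal K}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\barEmb}{\overline{\Emb}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sk}{\operatorname{sk}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\holim}{\operatorname{holim}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\N}{{\mathrm N}}
\newcommand{\sfT}{{\mathsf T}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}

\title[Collapse and non-collapse for long knots]{Collapse and non-collapse of the integral homotopy spectral sequence for spaces of long knots}
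\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, at an odd prime $p$, the Bousfield-Kan spectral sequence for the homotopy groups of the space of long knots in $\BR^d$, $d\ge5$, collapses at the $E^2$ page in total degrees below $2p(d-2)-2$. We also show that collapse in all degrees fails for every $d\ge3$ and every $p\ge5$. If moreover $d\geq5$ and $p\nmid d-1$, the first nonzero $d^2$ leaves total degree exactly $2p(d-1)-6$. For $d=3$ we nevertheless prove the main expected consequence of integral collapse: the Goodwillie-Weiss tower is a universal additive finite type invariant over $\BZ$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Emb(\BR,\BR^d)$, $d\ge3$, be the space of \emph{long knots}, that is, of smooth embeddings $\BR\to\BR^d$ which are standard near infinity. Let $\barEmb(\BR,\BR^d)$ be the homotopy fiber of its inclusion into the space of long immersions. Sinha \cite{Sin} constructed a cosimplicial space $\Kv^\bullet$ whose partial totalizations form the Goodwillie-Weiss tower of $\barEmb(\BR,\BR^d)$. Its term $\Kv^s$ is equivalent to the space $\Conf(s)$ of ordered configurations of $s$ points in $\BR^d$. The homotopy Bousfield-Kan spectral sequence of $\Kv^\bullet$ ($\pi$BKSS for short) has
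$$E^1_{-s,t}=\N^s\pi_t(\Kv^\bullet),\qquad d^r\colon E^r_{-s,t}\longrightarrow E^r_{-s-r,\,t+r-1},$$
where $\N$ denotes normalization. We call $s$ the \emph{filtration} and $t-s$ the \emph{total degree}. For $d\ge4$ the abutment is $\pi_{t-s}\barEmb(\BR,\BR^d)$.

Arone, Lambrechts, Turchin and Voli\'c \cite{ALTV} proved that the $\pi$BKSS collapses at $E^2$ after tensoring with $\BQ$, for $d\ge4$. Boavida de Brito and Horel \cite{BH} used Galois symmetries to show that many differentials vanish after localizing at a prime $p$. Their work covers the rational case for $d=3$. It also computes the $p$-local homotopy groups from $E^2$ in degrees below $2p+2d-4$ for $d\ge5$, and below $2p$ for $d=4$. Integral collapse was conjectured, for the framed variant with $d=3$, by Budney, Conant, Koytcheff and Sinha \cite{BCKS}. In the mod $2$ \emph{homology} spectral sequence with $d=3$, Marino and Salvatore \cite{MS} found a nonzero higher differential by computer. We know of no earlier example in the $\pi$BKSS.

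Our first result replaces the range of about $2p+2d$ by one of about $2pd$. Letting $p$ grow recovers the theorem of \cite{ALTV}.

\begin{thm}\label{T:collapse}
Let $d\ge4$, and localize the $\pi$BKSS at an odd prime $p$.
\begin{enumerate}
\item The differentials $d^2,\dots,d^{2p-3}$ vanish on all classes of total degree less than $2p(d-1)-6$.
\item All differentials $d^r$, $r\ge2$, vanish on all classes of total degree less than $2p(d-2)-2$ if $d\ge5$, and less than $2p+2$ if $d=4$.
\end{enumerate}
\end{thm}

The second result shows that some restriction on the degree is necessary.

\begin{thm}\label{T:noncollapse}
Let $d\ge3$ and let $p$ be an odd prime, with $p\geq5$ if $d$ is even. The $p$-local $\pi$BKSS does not collapse at the $E^2$ page. More precisely, a nonzero differential $d^r$, $r\ge2$, is supported by a class of filtration $3$ and total degree
$$\begin{cases}2p-3&\text{if }d=3,\\ 2p(d-1)-6&\text{if }d\ge4\text{ and }p\nmid d-1,\\ 2pd-8&\text{if }p\mid d-1.\end{cases}$$
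If $d\ge5$ and $p\nmid d-1$, then $r=2$.
\end{thm}

Thus there is no dimension in which the theorem of \cite{ALTV} holds over $\BZ$, or over any ring $\BZ[1/n]$. In the last case of Theorem \ref{T:noncollapse}, the bound in Theorem \ref{T:collapse}(1) is optimal, and the bound in (2) is within $2p-4$ of optimal.

Much of the interest in integral collapse comes from classical knots. Write $T_n$ for the $n$th Goodwillie-Weiss approximation of $\Emb(\BR,\BR^3)$, and $\sim_n$ for the $C_n$-equivalence relation of Goussarov and Habiro. Budney, Conant, Scannell and Sinha \cite{BCSS} conjectured that $\pi_0T_n$ is the universal additive invariant of type $\le n-1$ over $\BZ$. It is an additive invariant of this type by \cite{BCKS}. Kosanovi\'c \cite{Kos} proved that it is surjective, and that collapse in total degree $0$ implies universality. This gave the conjecture for $n\le7$, and $p$-locally for $n\le p+2$ \cite{BH,Kos}. We prove it without using any collapse.

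\begin{thm}\label{T:universal}
For every $n\ge1$ the evaluation map induces an isomorphism
$$\pi_0\Emb(\BR,\BR^3)/\!\sim_n\ \xrightarrow{\ \cong\ }\ \pi_0T_n .$$
Hence, for $d=3$ and $n\ge2$, the term $E^\infty_{-n-1,n+1}$ of the integral $\pi$BKSS is the group of knots $C_n$-equivalent to the unknot, modulo $C_{n+1}$-equivalence.
\end{thm}

The three proofs occupy the last three sections. For Theorem \ref{T:collapse}, we grade $E^1$ by the length of Whitehead products. The Galois argument of \cite{BH} shows that differentials preserve this weight modulo $p-1$. We add that, by orthogonal calculus, they cannot lower it, and we use Moore spaces to reduce all cycles to Whitehead products. (Orthogonal calculus was combined with embedding calculus, rationally, in \cite{ALV}.) For Theorem \ref{T:noncollapse}, we compose the bottom class of filtration $3$ with a map $x$ into $S^{2d-3}$. The result is a $d^1$-cycle if $x$ is a co-H-map. By looking at a parallel copy of the knot, we show that it can survive only if $x$ is a suspension. For Theorem \ref{T:universal}, we show by general position that every invariant of type $n$, with values in any abelian group, factors through $\pi_0T_{2n}$. For real-valued invariants this is a theorem of Voli\'c \cite{Vol}. Kosanovi\'c's theorem then lowers $2n$ to $n+1$.

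Several questions remain. We do not decide collapse at $p=2$, or at $p=3$ for even $d$, and we do not determine the long differentials between the two bounds of Theorem \ref{T:collapse}. Nor do we decide whether, for $d=3$, a higher differential hits total degree $0$. The term $E^2_{-n-1,n+1}$ is a finitely generated group of Jacobi trees \cite{Con}. So, by Theorem \ref{T:universal}, it is not hit if and only if this group is isomorphic to the $n$th Goussarov-Habiro quotient. Moriya \cite{Mor} proved a cohomological counterpart of this equivalence, and proposed a conjecture which would identify the inverse limits of the two sides of Theorem \ref{T:universal}.

The plan is as follows. Section \ref{S:local} collects facts on homotopy groups of spheres, and Section \ref{S:towers} contains two lemmas on totalization towers. The theorems are proved in Sections \ref{S:collapse}, \ref{S:noncollapse} and \ref{S:universal}. The proof of universality can be read on its own.

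\section{Stable and unstable $p$-local homotopy theory}\label{S:local}

In Sections \ref{S:local}--\ref{S:noncollapse}, $p$ is an odd prime, $q=2p-2$, and spheres and homotopy groups are localized at $p$. Fibers are homotopy fibers. We write $E$ for suspension and $\pi^S_j$ for the stable stems. Define an increasing function $\sigma$ by
$$\sigma(n)=(n+1)p-3\quad(n\text{ odd}),\qquad \sigma(n)=np-2\quad(n\text{ even}).$$
We use the following known facts. For the first three see \cite[Chapter XIII]{TodB} and \cite[Chapter 1]{Rav}.

\begin{itemize}
\item[(S1)] For $0<j\le 2q-1$, the group $\pi_j^S$ is $\BZ/p$ if $j=q-1$ or $j=2q-1$, and is zero otherwise.
\item[(S2)] An odd sphere is an H-space, so its self-map of degree $\lambda$ multiplies all homotopy groups by $\lambda$. For even $n$, suspension and composition with the Whitehead square $w_n$ give an isomorphism $\pi_{t-1}S^{n-1}\oplus\pi_tS^{2n-1}\cong\pi_tS^n$. Since $Ew_n=0$, every suspension on an odd sphere is a double suspension.
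\item[(S3)] For odd $n$ and $t<\sigma(n)$, the map $\pi_tS^n\to\pi_{t-n}^S$ is bijective. If also $n\ge5$, every element of $\pi_tS^n$ is a double suspension, by the mod $p$ Hopf invariant one theorem.
\item[(S4)] Let $P_i$ and $D_i$ be the stages and layers of the Goodwillie tower of the identity. For odd $n$, $D_iS^n$ is trivial unless $i=p^h$, and then its homotopy begins in degree $(n+1)p^h-2h-1$. For even $n$ there are fiber sequences $D_iS^{n-1}\to\Omega D_iS^n\to\Omega D_{i/2}S^{2n-1}$, where the last term is trivial for odd $i$ \cite{AM}.
\end{itemize}

It follows from (S2)--(S4) that, in degrees less than $\sigma(n)$, the fiber of $S^n\to P_iS^n$ has no homotopy if $i\ge2$, or if $i=1$ and $n$ is odd. If $i=1$ and $n$ is even, its homotopy in these degrees maps isomorphically onto $w_n\circ\pi_*S^{2n-1}$.

Consider a wedge of $c\ge2$ copies of $S^{l+1}$, $l\geq2$. Let $F(c,l)$ be the total fiber of the cube of its subwedges and collapse maps. The Hilton-Milnor theorem gives
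\begin{equation}\label{E:HM}
\Omega F(c,l)\simeq\prod_w\Omega S^{|w|l+1},
\end{equation}
where $w$ runs over the basic products involving all $c$ letters, and $|w|$ is the length. In the free graded Lie algebra over $\BZ_{(p)}$ on $c$ generators of degree $l$, taken inside the tensor algebra, let $L_k^c$ be the span of the brackets of length $k$ which involve every generator. The basic products $w$, and the squares $[w,w]$ of those of odd degree, give a basis. We regard elements of $L^c_k$ as Whitehead products $S^{kl+1}\to F(c,l)$.

\begin{lemma}\label{L:stable}
For $t<\sigma(cl+1)$, composing Whitehead products with suspensions gives an isomorphism
$$\bigoplus_{k\ge c}L^c_k\otimes\pi^S_{t-kl-1}\cong\pi_tF(c,l).$$
\end{lemma}
\begin{proof}
Split the even spheres in \eqref{E:HM} by (S2), and apply (S3).
\end{proof}

We call $k$ the \emph{weight} and $t-kl-1$ the \emph{stem} of a summand. Next we need co-H-maps which are not suspensions. The elements below are classical; for $m\ge2$ they belong to the unstable families of Toda \cite{Tod}.

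\begin{lemma}\label{L:x}
Let $m\ge1$. If $m=1$, put $t=2p$. If $m\ge2$, put $t=2m+qe-1$, where $e$ is the least integer greater than $m$ and prime to $p$. Then there is a co-H-map $x\colon S^t\to S^{2m+1}$ which is not a suspension.
\end{lemma}
\begin{proof}
For $m=1$ take a generator of $\pi_{2p}S^3\cong\BZ/p$. It is not a double suspension, and hence not a suspension.

Let $m\ge2$, so that $e-m\in\{1,2\}$, and put
$$j=t-3=(2mp-3)+q(e-m)-1\le 4mp-8.$$
Through degree $4mp-8$, the fiber $C$ of $S^{2m-1}\to\Omega^2S^{2m+1}$ has the homotopy groups of the Moore spectrum $S^{2mp-3}\cup_pe^{2mp-2}$ \cite{Tod}. So $\pi_jC\ne0$ by (S1). The map $C\to S^{2m-1}$ factors through the fiber $C'$ of $S^{2m-1}\to P_1S^{2m-1}$. We have
$$\pi_jC'\cong\pi_jD_pS^{2m-1}\cong\pi^S_{qe-2}\big((B\Sigma_p)_{qm-1}^\infty\big).$$
This stable homotopy group of the stunted classifying space lies below the first occurrence of $\beta_1$. It therefore equals the corresponding $J$-homology group, which is zero for $p\nmid e$ (see \cite[\S1.5]{Rav} and \cite{Tho}). Hence $\pi_jC\to\pi_jS^{2m-1}$ is not injective. By exactness, some $x\in\pi_tS^{2m+1}$ is not a double suspension, and by (S2) it is not a suspension.

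In both cases let $\nabla$ be the pinch map of $S^{2m+1}$, and write $\nabla\circ x=\sum_w w\circ h_w$ with $h_w\in\pi_tS^{2m|w|+1}$. We must show that $h_w=0$ for $|w|>1$. For $m=1$ the argument below applies with a negative stem throughout. The relation $(\lambda\vee\lambda)\nabla\simeq\nabla\lambda$ and (S2) give $(\lambda^{|w|}-\lambda)h_w=0$ for all integers $\lambda$. So we may assume $|w|=1+h(p-1)$ with $h\ge1$. For $m\geq2$ the stem of $h_w$ is then $q(e-hm)-2$, which is negative, $q-2$ or $2q-2$. By (S3) and (S1), $h_w=0$.
\end{proof}

\section{Towers associated to cosimplicial spaces}\label{S:towers}

Cosimplicial and bicosimplicial spaces are pointed, and are tacitly replaced by Reedy fibrant ones. For a bicosimplicial space $B$, put $\Tot_{a,b}B=\Hom(\sk_a\Delta^\bullet\times\sk_b\Delta^\bullet,B)$ and
$$\Tot_{(n)}B=\Hom\Big(\bigcup_{a+b\le n}\sk_a\Delta^\bullet\times\sk_b\Delta^\bullet,\ B\Big).$$
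The $i$th homotopy group of the $n$th layer of the tower $\Tot_{(n)}B$ is $\bigoplus_{a+b=n}\N^{a,b}\pi_{i+n}B$. The first differential is $\delta'+(-1)^a\delta''$, where $\delta'$ and $\delta''$ are the two alternating sums of cofaces. The following is a form of the Eilenberg-Zilber theorem.

\begin{lemma}\label{L:EZ}
There is a natural map of towers $\Tot_n(\diag B)\to\Tot_{(n)}B$ which induces the signed shuffle map on $E^1$.
\end{lemma}
\begin{proof}
The left Kan extension of $\sk_n\Delta^\bullet$ along the diagonal is $\sk_n(\Delta^\bullet\times\Delta^\bullet)$. Thus $\Tot_n(\diag B)=\Hom(\sk_n(\Delta^\bullet\times\Delta^\bullet),B)$, and the map is restriction. On layers it is computed from the triangulation of $\Delta^a\times\Delta^b$, whose top simplices are indexed by the shuffles and oriented by their signs.
\end{proof}

We also use the desuspension tower of Barratt and Hopkins \cite{Hop,Goe}. For $l\ge1$, let $Y_l^s$ be the join $S^l*\{0,\dots,s\}$, based in $S^l$. It is a wedge of $s$ copies of $S^{l+1}$, and $S^n\wedge Y_l^\bullet\simeq Y^\bullet_{l+n}$. The coaugmentation $S^l\to\Tot_1Y_l\simeq\Omega S^{l+1}$ is the suspension map. For $l\ge2$ the connectivity of $S^l\to\Tot_aY_l$ tends to infinity with $a$. For $l=1$ we still have $\Tot Y_1\simeq S^1$, since the totalization is the Bousfield-Kan $\BZ$-completion \cite{Hop,Goe}. A reflection of $S^l$ acts on $Y^\bullet_l$, and a superscript $+$ denotes the invariants. As $p$ is odd, taking invariants is exact.

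\begin{lemma}\label{L:desusp}
Let $m$ and $t$ be as in Lemma \ref{L:x}. There are integers $a>b\ge2$ such that
\begin{enumerate}
\item the image of $(\pi_{t-2}\Tot_aY_m)^+$ in $\pi_{t-2}\Tot_bY_m$ is contained in the image of $(\pi_{t-2}S^m)^+$;
\item the image of $\pi_{t-1}\Tot_bY_{2m}$ in $\pi_{t-1}\Tot_1Y_{2m}=\pi_tS^{2m+1}$ consists of suspensions.
\end{enumerate}
If $m\ge3$ and $p\nmid m+1$, one can take $a=4$ and $b=3$.
\end{lemma}
\begin{proof}
By connectivity, (2) holds for large $b$, and so does (1) when $m\ge2$. For $m=1$, the tower $\{\pi_{t-2}\Tot_aY_1\}_a$, before localization, consists of finitely generated groups and has $\lim=\lim^1=0$. It is therefore Mittag-Leffler \cite{Gra}, and so pro-zero. Thus (1) holds for $a$ much larger than $b$.

Now let $m\ge3$ and $p\nmid m+1$, so that $t=2p(m+1)-3$. Given a homotopy class of $\Tot_{s-1}$, the obstruction to finding a class of $\Tot_s$ with the same image in $\Tot_{s-2}$ lies in filtration $s$ of $E^2$. So it suffices to prove that
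\begin{itemize}
\item[(i)] $E^2(Y_m)^+$ vanishes in total degree $t-3$ and filtration $s\ge5$;
\item[(ii)] $E^2(Y_{2m})$ vanishes in total degree $t-2$ and filtration $s\ge4$.
\end{itemize}
Lemma \ref{L:stable} applies to the three $E^1$ terms which compute each of these groups. The differential $d^1$ comes from the complexes $L_k^*$, and $L_k^*$ is the normalization of the $k$th graded Lie power of the cosimplicial module $\pi_{l+1}Y^\bullet_l$. The normalization of this module is $\BZ_{(p)}$ in degree $1$.

If $p\nmid k$, the Dynkin idempotent makes the $k$th Lie power a retract of the $k$th tensor power, so $H^*(L_k^*)$ is free. Rationally, it is the weight $k$ part of a free graded Lie algebra on one generator, which vanishes for $k\ge3$. So $L_k^*$ is contractible for $p\nmid k$ and $k\geq3$. Only weights $k\ge s$ divisible by $p$ remain.

In (i) the reflection acts by $(-1)^k$, so $k$ is even. The stem $t-4+s-km$ is nonnegative and $s\le k$, so $k(m-1)\le t-4$. This forces $k<4p$, and hence $k=2p$. The stem is then $2p-7+s$, with $5\le s\le2p$. In (ii) we find in the same way that $k<2p$, so $k=p$, and the stem is $2p-6+s$ with $4\le s\le p$. In both cases the stem lies between $q$ and $2q-3$, and the group vanishes by (S1).
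\end{proof}

\section{Proof of Theorem \ref{T:collapse}}\label{S:collapse}

Put $m=d-2\ge2$ and $A=2p(m+1)-6$. We first split $E^1$ by weight in total degrees below $A$. We then realize the part of weight at least $k$ by a tower, and play that tower against the Galois action.

Let $F_s$ be the total fiber of the cube of configuration spaces on the subsets of $\{1,\dots,s\}$. The Fadell-Neuwirth fibrations give $F_s\simeq F(s-1,m)$. Let $Z_n$ be the fiber of the restriction from the derived space of $n$-truncated operad maps $E_1\to E_d$ to that of $2$-truncated ones. We quote the following from \cite[\S\S3--4]{BH}, which relies on the deloopings of \cite{Tur,BW}.

\begin{thm}\label{T:BH}
Let $d\geq3$.
\begin{enumerate}
\item The maps $\Tot_n\Kv^\bullet\to\Tot_2\Kv^\bullet\simeq\Omega^2S^{d-1}$ have compatible sections. The tower of their fibers is equivalent to $\{\Omega^2Z_n\}$, and to the Goodwillie-Weiss tower of $\Emb(\BR,\BR^d)$, for $n\ge2$.
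\item For $s\ge3$ the fiber of $Z_s\to Z_{s-1}$ is $\Omega^{s-2}F_s$, naturally in the target operad.
\item For each $\lambda\in\BZ_p^\times$, the $p$-completion of the tower $Z$ has a self-map whose effect on $\pi_*F_s\otimes\BZ_p$ is induced by a self-map of the $p$-completion of $\Conf(s)$ which multiplies $\pi_{d-1}$ by $\lambda$.
\end{enumerate}
\end{thm}

By (1), it suffices to treat the spectral sequence of $Z$. We also allow coefficients. Let $U$ be the sphere $S^{i+2}$ or a Moore space $M^{i+2}(p^a)=S^{i+1}\cup_{p^a}e^{i+2}$. The $E^1$ term in filtration $s$ and total degree $i$ is $[U,\Omega^{s-2}F_s]$. We have $A+s\le\sigma((s-1)m+1)$ for all $s\ge3$. So for $i<A$, Lemma \ref{L:stable} and the five lemma give
\begin{equation}\label{E:weights}
[U,\Omega^{s-2}F_s]\cong\bigoplus_{k\ge s-1}L_k^{s-1}\otimes\{U,S^{n}\},\qquad n=n(s,k)=km+3-s,
\end{equation}
where the braces denote stable maps. The stem $j=i+2-n$ of a nonzero summand is $0$ or at least $2p-3$, by (S1).

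We need to know how far the stable maps $\theta\in\{U,S^n\}$ desuspend. Since $n\ge2m$, we have $2m+1+j<\sigma(2m+1)$. Hence $\theta$ is represented by a unique homotopy class $\theta_0$ of maps into $S^{2m+1}$. If $k\ge3$, then $n\ge3m-1\ge2m+1$, so $\theta$ is an actual map $U\to S^n$. If $s\le k$, then even $n-1\ge2m+1$. If $k=2$, then $s=3$ and $n=2m$. In this case we will use only spheres $U$, and (S3) shows that $\theta$ is again an actual map $U\to S^n$. In all these cases $y\otimes\theta$ is the composite
$$U\xrightarrow{\ \theta\ }S^n\xrightarrow{\ y\ }\Omega^{s-2}F_s .$$
The self-map of Theorem \ref{T:BH}(3) multiplies it by $\lambda^k$, because $y$ is a sum of Whitehead products of length $k$ and $E^{s-2}\theta$ is a suspension.

\begin{prop}\label{P:weight}
For each $k\ge2$ there is a map of towers $R^k\to Z$ which, in total degrees less than $A$ and with any of the above coefficients, identifies $E^1(R^k)$ with the sum of the terms of weight at least $k$ in \eqref{E:weights}.
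\end{prop}
\begin{proof}
Replace $\BR^d$ by $\BR^2\oplus V$, so that $Z_n$ and $F_s$ become functors of an inner product space $V$. Let $\sfT_{k-1}$ be the approximation of degree $k-1$ in orthogonal calculus \cite{Wei}. It preserves fiber sequences, and it turns natural maps which are $(k\dim V-\mathrm{const})$-connected into equivalences. Define $R^k_n$ as the fiber of $Z_n\to\sfT_{k-1}Z_n$, evaluated at $V=\BR^m$. The layers of $R^k$ are the spaces $\Omega^{s-2}\operatorname{fiber}(F_s\to\sfT_{k-1}F_s)$.

The complement in $\BR^2\oplus V$ of finitely many points on the first axis is naturally a wedge of copies of $\Sigma S^V$. So \eqref{E:HM} takes the natural form $\Omega F_s\simeq\prod_w\Omega\Sigma S^{|w|V}$ for $V\ne0$. By connectivity, $\sfT_{k-1}$ kills the product of the factors with $|w|\ge k$.

Let $|w|<k$ and $i=\lfloor(k-1)/|w|\rfloor$. The functor $D_j(\Sigma S^{|w|V})$ is homogeneous of degree $j|w|$, so $P_i(\Sigma S^{|w|V})$ is polynomial of degree at most $k-1$. The map $\Sigma S^{|w|V}\to P_i(\Sigma S^{|w|V})$ is $((i+1)|w|\dim V-\mathrm{const})$-connected. It is therefore the $\sfT_{k-1}$-approximation. By the remark following (S4), its fiber contributes in our range only if the sphere is even and $2|w|\ge k$. It then contributes exactly the summand belonging to $[w,w]$, which has weight $2|w|$.
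\end{proof}

In particular, if $y\in L_k^{s-1}$ has total degree less than $A$, then $d^1y$ has weight at least $k$, and so $d^1y\in L_k^s$ for dimensional reasons. Moreover
\begin{equation}\label{E:d1}
d^1(y\otimes\theta)=d^1y\otimes\theta .
\end{equation}
For $s\le k$ this holds because $\theta$ desuspends to $S^{n-1}$. For $s=k+1$ we have $L^s_k=0$, so $y$ lifts one stage and both sides vanish.

\begin{proof}[Proof of Theorem \ref{T:collapse}]
Put $A_0=2pm-2$ if $m\ge3$, and $A_0=2p+2$ if $m=2$. Then $A_0\le A$. Let $(A',r')$ be either $(A,2p-3)$ or $(A_0,\infty)$. We prove by descending induction on $s$ that $d^r$, for $2\le r\le r'$, vanishes in filtration $s$ and total degrees less than $A'$. We do so for all coefficients when $s\ge4$, and for spheres when $s=3$. For large $s$ there are no classes in these degrees.

\emph{Step 1: classes of stem zero.} Let $y\in L_k^{s-1}$ have total degree $km+1-s<A'$, and put $n=n(s,k)$. If $d^1y=0$, put $\bar y=y$. If $d^1y$ is nonzero and divisible by $p^b$, $b\geq1$, let $\bar y$ be the composite of $y$ with the pinch map $M^n(p^b)\to S^n$. In either case $\bar y$ is a $d^1$-cycle in $E^1(R^k)$. We claim that $d^r\bar y=0$ there, and hence also in $E^r(Z)$, for $2\le r\le r'$.

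Suppose that $\bar y$ survives to $E^r(R^k)$, and let $z=\sum_{k'\ge k}z_{k'}$ in $E^1(R^k)$ represent $d^r\bar y$. By the inductive hypothesis, the target of $d^r\bar y$ in $E^r(Z)$ is hit by none of $d^2,\dots,d^{r-1}$. It is thus a subgroup of $E^2(Z)$, which is graded by weight by \eqref{E:d1}. Apply Theorem \ref{T:BH}(3) with $\lambda$ a primitive root modulo $p$. All groups are finitely generated, so completion loses nothing. We find that $(\lambda^{k'}-\lambda^k)z_{k'}$ is a $d^1$-boundary. So $z_{k'}$ is a boundary unless $k'=k+h(p-1)$ for some $h\ge0$.

Suppose that $z_{k'}\ne0$ for such a $k'$. Its stem is $r-1-h(p-1)m$, and $s+r\le k'+1$. If $h=0$, the stem is positive, so
$$r\ge2p-2,\qquad k\ge s+2p-3.$$
If $h\ge1$, then $r-1\ge h(p-1)m$, so
$$r\ge2p-1,\qquad k\ge s+(p-1)(m-1).$$
In both cases $r>2p-3$. Since $s\ge3$, in both cases also $km+1-s\ge A_0$. This contradicts the choice of $(A',r')$. So every $z_{k'}$ is a boundary. As $d^1$ preserves weight, $z$ is a boundary in $E^1(R^k)$, which proves the claim.

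\emph{Step 2: all classes.} Put $d^1\colon L_k^{s-1}\to L_k^s$ in Smith normal form. By \eqref{E:d1}, every $d^1$-cycle in \eqref{E:weights} is a sum of elements $y\otimes\theta$ of two kinds. Either $d^1y=0$, or $d^1y$ is nonzero and divisible by a power $p^b$ with $p^b\theta=0$. In the second case $s\le k$. Then $p^b\circ\theta_0$ is null by stability, and $\theta$ is obtained from $\theta_0$ by at least one suspension. So $\theta$ factors through the pinch map $M^n(p^b)\to S^n$.

In both cases, $y\otimes\theta$ is the composite of a class $\bar y$ from Step 1 with a map from $U$ to the domain of $\bar y$. Step 1 says that $\bar y$ lifts to the fiber of $Z_{s+r}\to Z_{s-1}$ for all $r\le r'$. Hence so does $y\otimes\theta$. This completes the induction.
\end{proof}

\section{Proof of Theorem \ref{T:noncollapse}}\label{S:noncollapse}

Put $m=d-2\ge1$. We replace a knot by two parallel strands, and study the second strand in the complement of the first. When $d$ is even, its homotopy class suffices. When $d$ is odd, we use pairs of points on it, as in the Dax invariant. Both constructions lead to a desuspension tower, to which Lemma \ref{L:desusp} applies.

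Let $I=[0,1]$, and let $H$ range over the nonempty finite unions of open intervals with disjoint closures in $(0,1)$. A functor of $H$ which inverts the inclusions that are bijective on $\pi_0$ amounts to a cosimplicial space, because $H\mapsto\pi_0H$ exhibits $\Delta$ as the localization of this poset; see \cite[Example 5.1.4]{GKW} and \cite[\S2]{AF}. Likewise, such a functor of two variables gives a bicosimplicial space.

Let $X(H)$ be the space of embeddings of $(I\setminus H)\times D^{d-1}$ in $I\times\BR^{d-1}$, standard near the ends, together with a regular homotopy to the inclusion. Then $X^s\simeq\Conf(s)$. The tower of $X^\bullet$ is the Goodwillie-Weiss tower of $\barEmb(\BR,\BR^d)$ \cite{GKW}, so its spectral sequence is the $\pi$BKSS.

Choose round disks $D',D''\subset D^{d-1}$ centered on the $x_2$-axis, on opposite sides of $x_2=0$. Define $B(H,H')$ in the same way as $X(H)$, with source $(I\setminus H)\times D'\sqcup(I\setminus H')\times D''$. Then $B^{a,b}\simeq\Conf(a+b)$, and restriction gives the \emph{cabling map} $X^\bullet\to\diag B$. Reflection in the last coordinate of $\BR^d$ acts on all of these by conjugation and preserves base points. We again write $+$ for the invariants.

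Let $\bar B$ be the fiber of the map from $B$ to the product of the spaces of the two separate strands. The subfunctor of $B$ on which each strand, with its regular homotopy, stays on its own side of $x_2=0$ maps to this product by an equivalence. So $\Omega\bar B$ is a natural equivariant retract of $\Omega B$. The groups
$$\N^{a,b}_t:=\N^{a,b}\pi_t\bar B$$
vanish if $a=0$ or $b=0$. Otherwise $\N^{a,b}_t$ is the subgroup of $\pi_t\Conf(a+b)$ killed by all the maps which forget a point.

\begin{lemma}\label{L:layers}
There is an equivariant equivalence $\bar B^{\bullet,1}\simeq Y_m^\bullet$. If $W^\bullet$ is the fiber of the map $\bar B^{\bullet,2}\to\bar B^{\bullet,1}\times\bar B^{\bullet,1}$ given by the codegeneracies, there is a cosimplicial map $\epsilon\colon W^\bullet\to Y^\bullet_{2m}$ such that $W^1\to Y^1_{2m}=S^{2m+1}$ is an isomorphism on $\pi_{2m+1}$.
\end{lemma}
\begin{proof}
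Let $M=M(H)$ be the complement of $(I\setminus H)\times D'$ in $I\times\BR^{d-1}$. It is naturally the homotopy pushout of $S^m\leftarrow S^m\times H\to H$, that is, $S^m*\pi_0H$. By isotopy extension, $\bar B^{\bullet,1}\simeq M$, and $\bar B^{\bullet,2}$ is the fiber of the map from the space of pairs of distinct points of $M$ to $\Conf(2)\simeq S^{m+1}$.

So $W$ is the fiber of $M\setminus\mathrm{pt}\to M\times S^{m+1}$. The deleted point is separated from the first strand by $x_2=0$. This map is therefore naturally the inclusion $M\vee S^{m+1}\to M\times S^{m+1}$, and Ganea's theorem gives $W\simeq\Sigma\,\Omega M\wedge\Omega S^{m+1}$. Let $\epsilon$ be the composite of the evaluation maps
$$\Sigma\,\Omega M\wedge\Omega S^{m+1}\longrightarrow\Omega M\wedge S^{m+1}\longrightarrow M\wedge S^m\simeq Y_{2m}.$$
For $M\simeq S^{m+1}$ it has degree $\pm1$ on the bottom cell.
\end{proof}

Let $\gamma_{ij}\in\pi_{m+1}\Conf(3)$ be the class of point $j$ turning around point $i$, and put $\iota=[\gamma_{13},\gamma_{23}]$. This generates $\N^3\pi_{2m+1}X^\bullet$. By Hilton's theorem, composition with $\iota$ is injective on $\pi_*S^{2m+1}$. The relations $\gamma_{ji}=(-1)^d\gamma_{ij}$ and $[\gamma_{ij},\gamma_{ik}+\gamma_{jk}]=0$ show that a permutation of the points acts on $\iota$ by its sign if $d$ is even, and trivially if $d$ is odd. The reflection negates each $\gamma_{ij}$, and so fixes $\iota$.

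\begin{prop}\label{P:nolift}
Let $x$ and $t$ be as in Lemma \ref{L:x}, and $a,b$ as in Lemma \ref{L:desusp}. Assume that $d$ is odd or that $p\ge5$. Then the class $f=\iota\circ x\in E^1_{-3,t}$ does not lift to the fiber of $\Tot_{a+1}X^\bullet\to\Tot_2X^\bullet$.
\end{prop}
\begin{proof}
Suppose that it does. By averaging, we may take the lift to be invariant. Apply the cabling map, Lemma \ref{L:EZ}, and the retraction onto $\bar B$. This gives an invariant class
$$\eta\in\pi_{t-3}\Tot_{(a+1)}\bar B.$$
Each shuffle contributes to its leading term by doubling the three points and then forgetting one point of each pair. This is a permutation of $\Conf(3)$. The three $(2,1)$-shuffles have signs $+,-,+$, and so do the three $(1,2)$-shuffles. Also $(-\iota)\circ x=-f$ by (S2). So in the exact sequence
\begin{equation}\label{E:three}
\N_t^{1,1}\xrightarrow{\ (\delta',-\delta'')\ }\N_t^{2,1}\oplus\N_t^{1,2}\longrightarrow\pi_{t-3}\Tot_{(3)}\bar B,
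\end{equation}
the image of $\eta$ in the last group comes from $(3f,3f)$ if $d$ is even, and from $(f,f)$ if $d$ is odd. Here $\N_t^{1,1}=\pi_tS^{m+1}$.

By Lemma \ref{L:layers}, $\Tot_{n,1}\bar B\simeq\Omega\Tot_nY_m$ for all $n$. As $\eta$ restricts to $\Tot_{a,1}\bar B$, Lemma \ref{L:desusp}(1) shows that its image in $\pi_{t-2}\Tot_bY_m$ comes from some $g\in(\pi_{t-2}S^m)^+$.

\emph{Suppose that $d$ is even.} The reflection acts by $-1$ on suspensions and fixes $w_m$. So (S2) gives $g=w_m\circ g'$ with $g'\in\pi_{t-2}S^{2m-1}$. Since $Ew_m=0$, the image of $w_m$ in $\Tot_2Y_m$ lifts to the second layer, where it is a multiple $c\iota$ of the generator. That layer is a double loop space, and so the image of $g$ in $\Tot_2Y_m$ comes from $\pm\iota\circ E^2(cg')\in\N_t^{2,1}$. It also comes from $3f$. Both classes are invariant, and $(\N_t^{1,1})^+=0$ by (S2). Hence they are equal, and $3x=\pm E^2(cg')$. As $p\ge5$, this contradicts the choice of $x$.

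\emph{Suppose that $d$ is odd.} Now $g=0$ by (S2). The class $\eta$ restricts to $\Tot_{b,2}\bar B$, since $b+2\le a+1$. This restriction has an invariant lift to the fiber of $\Tot_{b,2}\bar B\to\Tot_{b,1}\bar B$, which is $\Omega^2\Tot_bW^\bullet$. Let
$$v\in\pi_{t-1}\Tot_1W^\bullet=\pi_tW^1=\N_t^{1,2}$$
be the image of that lift. By Lemma \ref{L:desusp}(2), $\epsilon_*v$ is a suspension.

The normalized terms of $\bar B$ on the two axes are trivial, so $\Tot_{(3)}\bar B$ is the homotopy pullback of $\Tot_{2,1}\bar B$ and $\Tot_{1,2}\bar B$ over $\Tot_{1,1}\bar B$. It thus receives a map from $\Tot_{b,2}\bar B$, and $(0,v)$ has the same image as $(f,f)$ in \eqref{E:three}. Hence there is an invariant $u\in\N_t^{1,1}$ with
$$\delta'u=f,\qquad-\delta''u=f-v.$$
The transposition of $\Conf(2)\simeq S^{m+1}$ has degree $(-1)^d=-1$. So it is homotopic to the reflection, and it fixes $u$. Exchanging the two strands exchanges $\delta'$ and $\delta''$. It follows that $\delta''u$ is obtained from $\delta'u=f$ by a permutation of the three points. Permutations fix $f$, so $\delta''u=f$ and $v=2f$. By Lemma \ref{L:layers}, $\epsilon_*v$ is a unit multiple of $x$, which is not a suspension. This is again a contradiction.
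\end{proof}

\begin{proof}[Proof of Theorem \ref{T:noncollapse}]
We have $d^1\iota=0$, since $\N^4\pi_*X^\bullet$ begins in degree $3m+1$. As $x$ is a co-H-map, $d^1f=(d^1\iota)\circ x=0$. By Proposition \ref{P:nolift}, $d^rf\ne0$ for some $r$ with $2\le r\le a-2$. The total degree $t-3$ is $2p-3$ if $m=1$. Otherwise it is $2m+qe-4$, which equals $2p(d-1)-6$ for $e=m+1$ and $2pd-8$ for $e=m+2$. If $d\ge5$ and $p\nmid d-1$, we can take $a=4$, and then $r=2$.
\end{proof}

\section{Proof of Theorem \ref{T:universal}}\label{S:universal}

In this section $d=3$ and nothing is localized. Let $\calV_c$ be the subgroup of $H_0(\Emb(\BR,\BR^3);\BZ)$ spanned by the alternating sums of the resolutions of singular knots with at least $c$ transverse double points. The key statement is the following.

\begin{prop}\label{P:factor}
If two knots $K_0$ and $K_1$ have the same image in $\pi_0T_n$, then $[K_0]-[K_1]\in\calV_{\lceil(n+1)/2\rceil}$.
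\end{prop}

The difference $[K_0]-[K_1]$ will come from the total fiber of the chains on the cube of punctured knots. Following Vassiliev \cite{Vas}, we approximate the space of all curves by finite dimensional spaces. There we show that, in degree zero, this total fiber is generated by local contributions from generic singular knots.

Let $\calM$ be the space of smooth maps $I\to I\times\BR^2$ which have the same $1$-jets at $0$ and $1$ as $u\mapsto(u,0,0)$, and which send the interior to the interior. Fix open intervals $J_0,\dots,J_n$ with disjoint closures in $(0,1)$. For $S\subseteq[n]=\{0,\dots,n\}$, let $\calE_S\subset\calM$ be the open set of maps which embed $I\setminus\bigcup_{i\in S}J_i$. The extensions of an embedding over the holes form a convex set, so this cube is equivalent to the cube of punctured knots. Thus $\calE_\emptyset\simeq\Emb(\BR,\BR^3)$ and $T_n\simeq\holim_{S\ne\emptyset}\calE_S$ \cite{GKW,Kos}.

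For $O\subseteq\calM$, let $h_*(O)$ be the homology of the total complex of the cube of singular chains $C_*(O\cap\calE_S)$, graded so that its degree $j$ part is $\bigoplus_SC_{j+|S|}(O\cap\calE_S)$. There is an exact sequence
\begin{equation}\label{E:tfib}
h_0(\calM)\longrightarrow H_0(\calE_\emptyset)\longrightarrow H_0\big(\holim_{S\ne\emptyset}C_*(\calE_S)\big),
\end{equation}
and the second map factors through $H_0(T_n)$.

Let $\calP=\calP_D\subset\calM$ consist of the polynomial maps of degree at most $D$, where $D\ge4n+11$. It is an open semialgebraic subset of an affine space, and so is each $\calP\cap\calE_S$. Polynomials are dense and $\calE_S$ is open, so $H_*(\calE_S)=\operatorname{colim}_DH_*(\calP_D\cap\calE_S)$. Hence $h_*(\calM)=\operatorname{colim}_Dh_*(\calP_D)$.

A \emph{singularity} of $f\in\calP$ is a double point, that is, a pair $\{u,v\}$ with $u\ne v$ and $f(u)=f(v)$, or a critical point $\{u\}$ with $f'(u)=0$. All singularities lie in $(0,1)$. The \emph{support} of a singularity is the set of $i$ for which it meets $J_i$. So $f\in\calE_S$ if and only if $S$ meets every support. Let $K(f)$ be the subcomplex of the cochain complex of the cube spanned by these $S$, with $S$ in degree $|S|$.

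Call $f$ \emph{generic} if its singularities are at most $n+1$ pairwise disjoint double points, each with linearly independent tangent vectors, and none containing an endpoint of any $J_i$. The generic maps form an open semialgebraic set $G\subset\calP$.

\begin{lemma}\label{L:codim}
The semialgebraic set $\Sigma_j=\{f\in\calP: H^j(K(f))\ne0\}$ has codimension at least $j$, and $\Sigma_j\setminus G$ has codimension greater than $j$.
\end{lemma}
\begin{proof}
Let $f\in\Sigma_j$. Then $j\le n+1$ and no support is empty. Form a graph on $[n]\cup\{*\}$, with an edge $\{i,i'\}$ if $\{i,i'\}$ is a support of size two, and an edge $\{i,*\}$ if $\{i\}$ is a support. The complex $K(f)$ is a tensor product of free complexes, one for each component of this graph. The factor of a component with $v$ vertices has no cohomology above degree $v-1$. This is clear if the component contains $*$. If it does not, then the complement of any one vertex still meets every edge, so the differential into degree $v$ is onto.

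It follows that a spanning forest has at least $j$ edges. Choose $j$ of them, and for each one a singularity giving rise to it. The chosen double points, regarded as edges between points of $(0,1)$, contain no cycle. To see this, send the points of $J_i$ to $i$ and all other points to $*$. A cycle would give a closed walk in the spanning forest which uses no edge twice. So the walk is constant, and the cycle lies in a single $J_i$. But at most one chosen singularity has support $\{i\}$.

Now consider any pattern of $e$ double points containing no cycle and $z$ critical points, with $e+z\le n+2$. It involves $v\le2e+z$ parameter values. By Hermite interpolation, the values and derivatives of a polynomial at these $v$ points can be prescribed freely. So the pattern imposes $3(e+z)$ independent conditions. Letting the parameters vary, the maps having a pattern of this combinatorial type form a semialgebraic set of codimension at least
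$$3(e+z)-v\ge e+2z.$$
With $e+z=j$, this proves the first assertion.

The codimension exceeds $j$ unless $z=0$ and the $j$ double points are disjoint. It also exceeds $j$ if we require a parameter to be an endpoint of some $J_i$, or two branches to be tangent. If none of this occurs and $f\notin G$, then $f$ has a further singularity. Adding it to $j$ disjoint double points creates no cycle, so $f$ has a pattern with $e+z=j+1$. There are finitely many types of patterns, and the second assertion follows.
\end{proof}

\begin{lemma}\label{L:connective}
For every open semialgebraic $O\subseteq\calP$ we have $h_j(O)=0$ for $j<0$. The map $h_0(G)\to h_0(\calP)$ is onto.
\end{lemma}
\begin{proof}
Triangulate the one-point compactification of the affine space containing $\calP$, so that $\calP$, $O$, $G$ and the $\calP\cap\calE_S$ are unions of open simplices. The homology of an open union of open simplices is computed, naturally, by the complex of dual blocks. This complex has one generator of degree $\codim\tau$ for each of its simplices $\tau$.

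Filter the resulting total complex for $h_*(O)$ by codimension. The associated graded is the sum, over the simplices $\tau\subset O$, of the complexes $K(f)$ for $f\in\tau$, with $K^j(f)$ placed in degree $\codim\tau-j$. By Lemma \ref{L:codim}, each summand has homology only in nonnegative degrees. This gives the first assertion. The relative groups $h_*(\calP,G)$ are built from the simplices outside $G$, whose summands have homology only in positive degrees. This gives the second.
\end{proof}

\begin{lemma}\label{L:local}
Every $f\in G$ has a neighborhood $O$ in $G$ such that the image of $h_0(O)$ in $H_0(\calE_\emptyset)$ lies in $\calV_{\lceil(n+1)/2\rceil}$.
\end{lemma}
\begin{proof}
Let $f$ have $c$ double points. Near $f$, the signed distances $y_1,\dots,y_c$ between the corresponding pairs of branches are smooth functions, and their differentials are independent by interpolation. Choose a small open box $O$ in a chart with these as its first coordinates. A map in $O$ has a double point, with the same support as the $l$th double point of $f$, for each $l$ with $y_l=0$. It has no other singularities.

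So $O\cap\calE_S$ is defined by $y_l\ne0$ for those $l$ whose support misses $S$, and its components are contractible. Its $H_0$ is the tensor product, over these $l$, of the groups $\BZ[-]\oplus\BZ([+]-[-])$. The cube of these groups splits into summands indexed by the subsets $\Lambda\subseteq\{1,\dots,c\}$. The summand of $\Lambda$ is $\BZ$ when $S$ misses the supports of all $l\in\Lambda$, and is zero otherwise. At $S=\emptyset$ it is generated by the alternating sum of the resolutions of a singular knot with $|\Lambda|$ double points.

The total complex of this summand is acyclic unless the supports of the $l\in\Lambda$ cover $[n]$. Each support has at most two elements, so in that case $2|\Lambda|\ge n+1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:factor}]
By \eqref{E:tfib}, the class $[K_0]-[K_1]$ comes from $h_0(\calM)$. It thus comes from $h_0(\calP_D)$ for some $D$, and from $h_0(G)$ by Lemma \ref{L:connective}. Cover $G$ by Euclidean balls, each contained in a neighborhood as in Lemma \ref{L:local}. Chains have compact support, so our class comes from a finite union of these balls. By Lemma \ref{L:connective}, the Mayer-Vietoris sequence of any two open semialgebraic sets gives a surjection
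$$h_0(O_1)\oplus h_0(O_2)\longrightarrow h_0(O_1\cup O_2).$$
So the class is a sum of classes coming from single balls, and Lemma \ref{L:local} applies to each.
\end{proof}

It remains to combine Proposition \ref{P:factor} with three known results. Write $ev_n(K)\in\pi_0T_n$ for the image of a knot $K$.
\begin{itemize}
\item[(K1)] $K_0\sim_nK_1$ if and only if $[K_0]-[K_1]\in\calV_n$. The $\sim_n$-classes form an abelian group under connected sum \cite{Gou}, \cite[\S6]{Hab}.
\item[(K2)] The $\pi_0T_n$ form a tower of abelian groups, and $ev_n$ is additive and constant on $\sim_n$-classes \cite{BCKS}.
\item[(K3)] $ev_n$ is onto, and every element of the kernel of $\pi_0T_{n+1}\to\pi_0T_n$ has the form $ev_{n+1}(L)$, where $L$ is $C_n$-equivalent to the unknot. This is the main theorem of \cite{Kos}, which realizes every component of the layer by capped gropes of degree $n$. Cobordism by such gropes is $C_n$-equivalence \cite{CT}.
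\end{itemize}

\begin{proof}[Proof of Theorem \ref{T:universal}]
By (K1)--(K3), the map in the theorem is a surjective group homomorphism. Suppose that $ev_n(K)=0$. We construct knots $K_l\sim_nK$ with $ev_l(K_l)=0$ for all $l\ge n$, starting from $K_n=K$. Given $K_l$, (K3) provides a knot $L$, $C_l$-equivalent to the unknot, with $ev_{l+1}(L)=-ev_{l+1}(K_l)$. Put $K_{l+1}=K_l\#L$.

The knot $K_{2n}$ has the same image in $\pi_0T_{2n}$ as the unknot. By Proposition \ref{P:factor} and (K1), it is $C_n$-equivalent to the unknot. Hence so is $K$, and the map is injective.

Finally, for $n\ge2$, Theorem \ref{T:BH}(1) identifies $E^\infty_{-n-1,n+1}$ with the kernel of $\pi_0T_{n+1}\to\pi_0T_n$. This gives the last assertion.
\end{proof}

\end{document}
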